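\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{corollaryintro}{Corollary}
\newtheorem*{variant}{Variant}
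\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Counting abelian points of bounded height]{Counting abelian points of bounded height on varieties with ample cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ellenberg--Lawrence--Venkatesh and Brunebarbe--Maculan count points of bounded height over a fixed number field $K$. Here we let the degree of the points grow. We prove that a smooth projective variety with ample cotangent bundle, of any dimension, has only finitely many points of bounded height over the maximal abelian extension of $K$. A logarithmic version holds after a finite \'etale cover, and applies to ball quotients and to moduli spaces of curves.
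\end{abstract}

\maketitle

\section{Introduction}

We first describe the counting problem and the class of varieties for which we solve it.

\subsection{Points of bounded height}

\subsubsection{Number fields}
Let $K$ be a number field and $U$ an open subset of a projective variety over $K$. Ellenberg, Lawrence and Venkatesh \cite{ELV} proved that the number of $S$-integral points of $U$ of bounded height grows subpolynomially when $U$ carries a geometric variation of Hodge structures with quasi-finite period map. Brunebarbe and Maculan \cite{BM} showed that a large fundamental group suffices. Both results are steps towards the conjectures of Lang and Vojta. Proofs of the Bombieri--Lang conjecture and of Vojta's conjecture have now been announced (see the accounts in \cite{Ann1,Ann2}). We do not use them, and they do not address the problem studied here, which concerns points of bounded height and unbounded degree.

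\subsubsection{Abelian extensions}
Let $K^\ab$ be the maximal abelian extension of $K$ and $h$ the logarithmic height attached to an ample line bundle. Before asking how the set
\[ \{x\in U(K^\ab) : h(x)\le c\} \]
grows with $c$, one has to know that it is finite. This often fails, even for large fundamental groups:
\begin{itemize}
\item if $U$ is an abelian variety with complex multiplication defined over $K$, all its torsion points lie in $U(K^\ab)$;
\item if $U=\bbP^1\smallsetminus\{0,1,\infty\}$, every root of unity whose order is not a prime power is an integral point of height zero.
\end{itemize}
In the spirit of Lang's conjectures, one expects finiteness on projective varieties that receive no non-constant map from a connected algebraic group.

The literature mostly treats \emph{small} values of $c$. Height gaps over $K^\ab$ are due to Amoroso--Dvornicich and Amoroso--Zannier for $\mathbb{G}_m$ \cite{AD,AZ}, to Baker--Silverman for abelian varieties \cite{BS}, and to Ferraguti--Pagano for dynamical heights \cite{FP}. For arbitrary $c$, Bombieri and Zannier \cite{BZ} proved finiteness over abelian extensions of bounded exponent, where it already holds for $\bbP^1$. Dvornicich and Zannier \cite{DZ} studied cyclotomic points whose coordinates are algebraic integers with bounded conjugates.

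\subsection{Ample cotangent bundles}
Fix an embedding $K\subset\bbC$. Let $X$ be a smooth projective variety over $K$, let $D$ be a simple normal crossing divisor on $X$, possibly empty, and set $U=X\smallsetminus D$.

\subsubsection{Definition}
A vector bundle $G$ on $X$ is \emph{ample over $U$} if, given an ample line bundle $A$, there is $k\ge1$ such that the global sections of $\Sym^kG\otimes A^{-1}$ generate it at every point of $U$. For $U=X$ this is ordinary ampleness.

\subsubsection{The role of the fundamental group}\label{sec:depth}
A \emph{boundary disc} is a holomorphic map from the unit disc to $X(\bbC)$ under which the preimage of $D$ is the origin. A finite \'etale cover $U'\to U$ has \emph{depth at least $e$} if every boundary disc whose restriction to the punctured disc lifts to $U'$ meets $D$ with multiplicity at least $e$. The condition is empty when $D$ is.

The loops around boundary discs of multiplicity less than $e$ fall into finitely many conjugacy classes. Therefore, if no boundary disc gives a trivial loop in the \'etale fundamental group of $U_\bbC$, then covers of any given depth exist over a finite extension of $K$.

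\begin{example}\label{ex:list}
In the following cases $\Omega_X(\log D)$ is nef and ample over $U$, and there are covers of every depth (see \ref{sec:examples} for the last two):
\begin{enumerate}
\item $D$ is empty and $\Omega_X$ is ample. This includes general complete intersections of high multidegree whose codimension is at least their dimension \cite{BD,Xie}. In dimension at least two these are simply connected.
\item $U$ is the quotient of the complex ball by a torsion-free lattice with unipotent parabolic elements, and $X$ is its toroidal compactification.
\item $U$ is a moduli space of curves of genus $g\ge2$ with a suitable level structure.
\end{enumerate}
\end{example}

\subsection{Main result}

\begin{maintheorem}
Suppose that $\Omega_X(\log D)$ is nef and ample over $U$. Then there is an integer $e$ such that, for every finite \'etale cover $\pi\colon U'\to U$ of depth at least $e$ and every real number $c$, the set
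\[ \{x\in U'(K^\ab) : h(\pi(x))\le c\} \]
is finite. In particular, a smooth projective variety over $K$ with ample cotangent bundle has only finitely many $K^\ab$-points of bounded height.
\end{maintheorem}

The integer $e$ does not change when $K$ is enlarged. The example of $\bbP^1\smallsetminus\{0,1,\infty\}$ shows that a cover is needed in general.

\begin{corollaryintro}
Let $g\ge2$. There is a variety $M$, finite \'etale and surjective over the moduli stack of smooth curves of genus $g$ over $\bar\bbQ$, with the following property. For every number field $K$ over which this cover is defined and every $c$, only finitely many points of $M(K^\ab)$ correspond to curves of stable Faltings height at most $c$.
\end{corollaryintro}

Less positivity is needed when few primes ramify.

\begin{variant}
Suppose that $X(\bbC)$ has a K\"ahler metric with non-positive holomorphic bisectional curvature and negative holomorphic sectional curvature. Let $\cK$ be an abelian extension of $K$ whose ramified primes have Dirichlet density zero. Then $X(\cK)$ has only finitely many points of bounded height.
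\end{variant}

The variant covers smooth compact quotients of bounded symmetric domains by torsion-free lattices, and smooth projective varieties with an immersive period map. Whether these satisfy the same finiteness over all of $K^\ab$ is left open, as is the case of arbitrary hyperbolic varieties with large fundamental group. The proofs give no bound for the number of points.

\medskip
The proof has an arithmetic half and a geometric half. Let $Y$ be a smooth, projective, geometrically integral variety over $K$ of dimension $d\ge1$, with a very ample line bundle $L$. For a prime $\fp$ of good reduction with $K_\fp=\bbQ_p$, let $E_\fp$ be the bundle of Frobenius--Witt differentials on the reduction $Y_\fp$. It is an extension of $\Fr^*\Omega_{Y_\fp}$ by $\cO_{Y_\fp}$, recalled in \ref{sec:FW}. Consider two conditions:
\begin{itemize}
\item[(F)] there is $m\ge1$ such that $\Sym^mE_\fp\otimes L^{-2p}$ has a non-zero section for all but finitely many such $\fp$;
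\item[($\Delta$)] there is $m\ge1$ such that the global sections of $\Sym^m\Omega_Y\otimes L^{-1}$ generate it at the generic point.
\end{itemize}

\begin{theoremintro}\label{thm:arith}
Let $\cK$ be an abelian extension of $K$. Assume \textup{(F)}. Assume also either \textup{($\Delta$)}, or that the primes ramified in $\cK$ have Dirichlet density zero. Then no subset of $Y(\cK)$ of bounded height is Zariski dense.
\end{theoremintro}

\begin{theoremintro}\label{thm:geom}
Let $B$ be a simple normal crossing divisor on $Y$, and $G\subset\Omega_Y(\log B)$ a nef locally free subsheaf of rank $d$. Let $A$ be a big and globally generated line bundle, and let $k\ge1$ and $e>2dk$ be integers. Suppose that $A(-eB)$ and $\Sym^kG\otimes A^{-1}$ have non-zero sections. Then \textup{(F)} holds. If moreover $\Sym^kG\otimes A^{-1}$ is generically generated by global sections, then \textup{($\Delta$)} holds.
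\end{theoremintro}

Here is the idea behind Theorem \ref{thm:arith}. As in \cite{AD,AZ}, each prime $\fp$ provides a conjugate of an abelian point $x$ which is $\fp$-adically close to $x$, or to its image by Frobenius. As the Galois group is commutative, a finite set $S$ of primes provides a cube of conjugates with a congruence along each edge. We show that each edge forces a contribution $\epsilon\log p/p$ to the total height of the cube. The cube has $\#S/2$ edges per vertex and $\sum\log p/p$ diverges, so the height cannot stay bounded.

The difficulty is that these cubes lie on a subvariety of a power of $Y$ about which nothing is known. The constant $\epsilon$ must therefore be independent of its dimension, its degree and its reductions. We achieve this with the arithmetic Hodge index theorem, and this is where the cotangent bundle enters.

\subsubsection*{Organization of the paper}
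Section 2 proves Theorem \ref{thm:geom}, and section 3 proves Theorem \ref{thm:arith}. Section 4 deduces the remaining statements.

\subsubsection*{Conventions}
A \emph{prime} $\fp$ is from now on a prime of $K$ with $K_\fp=\bbQ_p$. These have density one. Valuations above $\fp$ are normalized by $v(p)=1$. \emph{Almost all} means all but finitely many; objects defined over $K$ are tacitly spread out and reduced at almost all primes. Projective bundles parametrize quotients.

\section{Geometry}

In this section and the next, $Y$, $d$ and $L$ are as above. Let $\cY$ be the closure of $Y$ in a projective space over $\cO_K$, for the embedding given by $L$. When a prime $\fp$ is fixed, we work over the local ring of $\cO_K$ at $\fp$. We only consider primes where $\cY$ is smooth with geometrically integral fiber $Y_\fp$.

\subsection{Frobenius--Witt differentials}\label{sec:FW}

\subsubsection{Definition}
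Let $I_F$ be the ideal in $\cY\times\cY$ of the graph of the Frobenius map $\Fr\colon Y_\fp\to Y_\fp$. Let $I_\Delta$ be the ideal of the diagonal of $\cY$. In homogeneous coordinates,
\begin{equation}\label{eq:ideals}
I_F=(p,\ x_i^py_j-x_j^py_i),\qquad I_\Delta=(x_iy_j-x_jy_i).
\end{equation}
Identify the graph with $Y_\fp$ by the first projection and set $E=E_\fp=I_F/I_F^2$. By \eqref{eq:ideals}, $E\otimes L^{2p}$ is globally generated.

The name comes from \cite{Sai}. The bundle $E$ describes Buium's first $p$-jet space, whose positivity at a given prime is studied in \cite{Bui} for curves and in \cite{MM} in higher dimension. We need estimates that are uniform in $p$.

Let $w_0\in E$ be the class of $p$. For a local function $g$ on $\cY$, let $w(g)$ be the class of $\pr_2^*g-\pr_1^*g^p$. Then $w(gg')=g^pw(g')+g'^pw(g)$, and $w(g)\mapsto\Fr^*dg$ defines an exact sequence
\[ 0\longrightarrow\cO\,w_0\longrightarrow E\longrightarrow\Fr^*\Omega_{Y_\fp}\longrightarrow0. \]
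If $t_1,\dots,t_d$ are \'etale coordinates, then $w_0$ and the $w_i:=w(t_i)$ form a basis of $E$.

\subsubsection{The connection}
The next lemma describes the connection on the torsor of Frobenius lifts used by Ogus and Vologodsky \cite{OV}.

\begin{lemma}\label{lem:connection}
There is a connection $\nabla$ on $E$ with $\nabla w_0=0$ and $\nabla w(g)=-g^{p-1}dg\otimes w_0$. For $m<p$, every non-zero $\nabla$-stable subspace of the generic fiber of $\Sym^mE$ contains $w_0^m$.
\end{lemma}

\begin{proof}
Define $\nabla$ by these formulas on the basis $w_0,\dots,w_d$. Let $\phi$ be the local lift of Frobenius modulo $p^2$ with $\phi(t_i)=t_i^p$. Taylor's formula gives
\[ w(g)=\sum_i(\partial_ig)^pw_i+\frac{\phi(g)-g^p}{p}\,w_0. \]
The differential of the last coefficient is $\sum_i(\partial_ig)^pt_i^{p-1}dt_i-g^{p-1}dg$. So the formula for $\nabla w(g)$ holds for all $g$, and $\nabla$ does not depend on the coordinates.

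The operator $\nabla_i:=\nabla_{\partial_i}$ is a derivation of $\bbF_p(Y_\fp)[w_0,\dots,w_d]$, hence so is $\nabla_i^p$. The latter kills functions and the $w_j$ with $j\ne i$, and it sends $w_i$ to $-(p-1)!\,w_0=w_0$. Thus $\nabla_i^p=w_0\,\partial/\partial w_i$. A suitable product of these operators turns a non-zero form of degree $m<p$ into a non-zero multiple of $w_0^m$.
\end{proof}

\begin{proposition}\label{prop:many}
Assume \textup{(F)}. There is an integer $a\ge1$ such that, for almost all $\fp$, there are a subsheaf $\cJ\subset\Sym^mE$ and a non-zero $R\in H^0(Y_\fp,L^{ap})$ with the following properties: $\cJ\otimes L^{-p}$ is globally generated, and $Rw_0^m$ is a section of $\cJ\otimes L^{ap}$.
\end{proposition}

\begin{proof}
Let $N=\binom{m+d}{d}$ be the rank of $\Sym^mE$. Fix a transcendence basis $t_1,\dots,t_d$ of $K(Y)$ and a non-zero $\rho\in H^0(Y,L^b)$ such that the $\rho\,\partial_i$ are regular. Equip $L^{-2p}=\Fr^*L^{-2}$ with its canonical connection, which is generically trivial.

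Let $\sigma$ be a non-zero section of $\Sym^mE\otimes L^{-2p}$. The subspaces of the generic fiber spanned by the derivatives $\nabla_{i_1}\cdots\nabla_{i_j}\sigma$ of order at most $n$ increase with $n$, and they are constant for $n\ge N$. By Lemma \ref{lem:connection} the last one contains the line spanned by $w_0^m$. Each derivative adds at most $2\divi\rho$ to the poles. So this subspace has a basis
\[ \sigma_1,\dots,\sigma_\nu\in H^0(\Sym^mE\otimes L^{2Nb-2p}). \]
Let $\cJ$ be the image of the corresponding map $(L^{2p-2Nb})^{\oplus\nu}\to\Sym^mE$. For $p\ge2Nb$ the sheaf $\cJ\otimes L^{-p}$ is globally generated.

Complete the $\sigma_j$ to a generic basis by sections of the globally generated bundle $\Sym^mE\otimes L^{2pm}$, and let $R_0$ be the determinant of this basis. By Cramer's rule, $R_0w_0^m$ is a combination of $\sigma_1,\dots,\sigma_\nu$ with regular coefficients. Since $\det E=\omega_Y^p$, the determinant $R_0$ is a section of $\omega_Y^{pn_0}\otimes L^j$, where $n_0$ depends only on $m$ and $d$, and $j\le2pmN$. Multiply it by the $pn_0$-th power of a fixed non-zero section of some $L^{b'}\otimes\omega_Y^{-1}$, and by a power of a coordinate. This gives $R$, with $a=b'n_0+2mN$.
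\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}
Let $\xi$ be the tautological class on $\bbP(G)$.

\begin{lemma}\label{lem:RR}
Let $T\subset Y$ be a smooth closed subvariety of pure dimension $n$, and let $s_T$ be the degree of $\xi^{n+d-1}$ on $\bbP(G_{|T})$. For every large enough integer $l$ there is a polynomial
\[ P_T(m)=\frac{s_T}{(n+d)!}\,m^{n+d}+O(m^{n+d-1}) \]
with the following property. Fix $m$, and let $\cS$ be a bundle on $T_\fp$ having a filtration with quotients $\Fr^*(\Sym^iG\otimes L^l)$ for $0\le i\le m$. Then, as $p\to\infty$,
\[ h^0(T_\fp,\cS)=P_T(m)\,p^n+O_m(p^{n-1}). \]
\end{lemma}

\begin{proof}
We first show that the quotients have no higher cohomology, following \cite{Ara}. Since $G$ is nef, Kodaira vanishing on $\bbP(G_{|T})$ gives an integer $l_0$ such that $\Sym^iG_{|T}\otimes L^{l_0}$ is $0$-regular for all $i\ge0$. Choose $r_0\ge1$ such that $\cO_T$ is $r_0$-regular. The kernel of the evaluation map of a $0$-regular bundle is then $r_0$-regular. Hence, for $l>l_0+nr_0$, the bundle $\Sym^iG_{|T}\otimes L^l$ has a left resolution whose first $n+1$ terms are sums of positive powers of $L$.

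Reduce these partial resolutions, for $i\le m$, modulo a large prime, and pull them back by $\Fr$. Their terms become acyclic by Serre vanishing. The claim follows by dimension shifting.

Set $M=\Sym^m(\cO\oplus G)\otimes L^l$. The map $\Fr^*$ multiplies $\mathrm{ch}_j$ by $p^j$, so Riemann--Roch gives
\[ h^0(\cS)=\chi(T_\fp,\Fr^*M)=p^n\int_T\mathrm{ch}_n(M)+O_m(p^{n-1}). \]
The class $\mathrm{ch}_j(M)$ is a polynomial in $m$ of degree at most $d+j$. So $\int_T\mathrm{ch}_n(M)$ has the same coefficient of $m^{n+d}$ as $\chi(T,M)$, namely $s_T/(n+d)!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
The count below is the one in Siu's bigness criterion. The use of high multiplicities to absorb logarithmic poles is familiar from \cite{Bru,Cad}.

Let $E^{\log}\subset E(pB)$ be generated by $E$ and the $w(t)/t^p$, where $t$ runs over local equations in $\cY$ of the components of $B$. By the product rule for $w$, it is an extension of $\Fr^*\Omega(\log B)$ by $\cO w_0$. Let $E_G$ be the preimage of $\Fr^*G$ in $E^{\log}$. If $e$ divides $m$, there are injections
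\[ \Sym^mE_G\otimes A^{-mp/e}\hookrightarrow(\Sym^mE_G)(-mpB)\hookrightarrow\Sym^mE. \]
Set $\cS=\Sym^mE_G\otimes L^{lp}$, with $l$ large. This bundle has a filtration as in Lemma \ref{lem:RR}. It suffices to find a non-zero section of
\[ \cS':=\cS\otimes A^{-mp/e}\otimes L^{-(l+2)p}. \]

Choose smooth divisors $H\in|A|$ and $H'\in|L|$ over $K$. Pass from $\cS$ to $\cS'$ by subtracting one copy of $H$ or $H'$ at a time. As $A$ and $L$ are globally generated, each step lowers $h^0$ by at most $h^0(H_\fp,\cS)$ or $h^0(H'_\fp,\cS)$ respectively. Lemma \ref{lem:RR} yields
\[ h^0(\cS')\ge\Big(\Big(\frac{s_Y}{2d}-\frac{s_H}{e}\Big)\frac{m^{2d}}{(2d-1)!}+O(m^{2d-1})\Big)p^d+O_m(p^{d-1}). \]
The class $k\xi-A$ is effective, $A$ is big and $\xi$ is nef. Hence $\xi$ is big, so that $s_Y>0$, and
\[ ks_Y-s_H=(k\xi-A)\cdot\xi^{2d-2}\ge0. \]
Since $e>2dk$, the leading coefficient is positive. Taking $m$ large, and then $p$ large, proves (F).

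For ($\Delta$), note that $A(-kB)$ is big because $k<e$. So $A^j(-kjB)\otimes L^{-1}$ has a non-zero section for some $j\ge1$. It gives a generically bijective map
\[ \Sym^{kj}G\otimes A^{-j}\longrightarrow\Sym^{kj}\Omega_Y\otimes L^{-1}, \]
whose source is generically generated by global sections.
\end{proof}

\section{Arithmetic}

Let $\bar L$ be $\cO(1)$ on $\cY$ with the Fubini--Study metric. It is nef. The height of a point $x$ with respect to an arithmetic divisor is the arithmetic degree along $x$ divided by $[K(x):K]$. We write $h=h_{\bar L}$.

\subsection{Congruences}

\subsubsection{The two types}
We attach to a prime $\fp$ one of two sets of data:
\[
\text{type } F:\ (I,q,\delta)=(I_F,\,p,\,1),\qquad\quad
\text{type } \Delta:\ (I,q,\delta)=(I_\Delta,\,1,\,1/p).
\]
In both cases $\delta/q=1/p$, and $I\otimes(L^q\boxtimes L)$ is globally generated by \eqref{eq:ideals}. The following lemma is a form of the congruences of \cite{AD,AZ}.

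\begin{lemma}\label{lem:congruence}
Let $x\in Y(K^\ab)$. Give $\fp$ the type $F$ if it is unramified in $K(x)$, and the type $\Delta$ otherwise. There is $\sigma\in\mathrm{Gal}(K(x)/K)$, non-trivial in type $\Delta$, with the following property: for every conjugate $x'$ of $x$ and every place $v$ above $\fp$, the ideal $I$ has $v$-adic valuation at least $\delta$ at $(x',\sigma x')$.
\end{lemma}

\begin{proof}
In type $F$, take the Frobenius element.

In type $\Delta$, fix $v$. By the local Kronecker--Weber theorem, $K(x)_v\subset\bbQ_p^\nr(\zeta)$ for a root of unity $\zeta$ of order $p^n$. Take $n\ge1$ minimal. Some automorphism of $\bbQ_p^\nr(\zeta)$ over $\bbQ_p^\nr(\zeta^p)$ then restricts to an element $\sigma\ne1$ on $K(x)$. It multiplies $\zeta$ by a $p$-th root of unity, and the ring of integers is $\bbZ_p^\nr[\zeta]$. So $v(\sigma\alpha-\alpha)\ge1/(p-1)$ for all $v$-integral $\alpha\in K(x)$. Since the Galois group is commutative, the same $\sigma$ works at every place above $\fp$.
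\end{proof}

\subsubsection{Auxiliary data}\label{sec:data}
Assume (F). Assume also ($\Delta$) whenever the type $\Delta$ is used. Then there are integers $a,m\ge1$, with $m$ depending on the type, such that for almost all $\fp$ there are an ideal $J$ with $I^{m+1}\subset J\subset I^m$ and a section $R$ of $L^{aq}$ on $\cY$, non-zero modulo $\fp$, satisfying:
\begin{enumerate}
\item[(J1)] $(J/I^{m+1})\otimes\pr_1^*L^{-q}$ is globally generated;
\item[(J2)] $(\pr_1^*R)\,p^m\in J$ in type $F$, and $(\pr_1^*R)\,I^m\subset J$ in type $\Delta$.
\end{enumerate}
Indeed, in type $F$ we have $I^m/I^{m+1}=\Sym^mE$, and we apply Proposition \ref{prop:many}. The section $R$ lifts to $\cY$ by Serre vanishing. In type $\Delta$ we have $I^m/I^{m+1}=\Sym^m\Omega$. We take the subsheaf generated by the sections in ($\Delta$), and a fixed $R$ killing the quotient. Multiplying $R$ by a power of a coordinate makes $a$ the same for both types.

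For $x\in Y(\bar K)$, let $\eta_\fp(x)\in[0,1]$ be the average of $\min\{1,v(R^{p/q}(x))\}$ over the $K$-embeddings of $K(x)$ in $\bar K_\fp$.

\subsection{A sieve}
A sequence of points is \emph{generic} if every proper closed subset contains only finitely many of its terms. The next lemma, akin to the determinant method, says that such a sequence can seldom reduce into the divisor of $R$.

\begin{lemma}\label{lem:sieve}
Let $(x_i)$ be a generic sequence in $Y(\bar K)$ with $h(x_i)\le c$. Let $\eta\in(0,1]$ be rational. Let $S$ be a finite set of primes, each with a type, such that $\eta_\fp(x_i)\ge\eta$ for $\fp\in S$ and all large $i$. Then
\[ \sum_{\fp\in S}\frac{\log p}{p}\le\frac{8dac}{\eta^2}. \]
\end{lemma}

\begin{proof}
Set $\theta=\eta/(4da)$. Let $n$ be large and such that the numbers $k_\fp=\theta n/p$ are integers. Write $M_n=H^0(\cY,L^n)$, and let $N_n$ be its rank.

Locally at $\fp$, the quotient of $M_n$ by $(R^{p/q})^{k_\fp}M_{n-a\theta n}$ is torsion-free, because $Y_\fp$ is integral. Its rank is at most $2da\theta N_n$. Hence the sections lying in the ideal $(R^{p/q},p)^{k_\fp}$ for all $\fp\in S$ form a subgroup of $M_n$ whose index $\iota$ satisfies
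\[ \log\iota\le2da\theta N_n\sum_{\fp\in S}k_\fp\log p. \]

Take $N_n$ linearly independent monomials and multiply them by a $\bbZ$-basis of $\cO_K$. By the pigeonhole principle, the subgroup contains a non-zero combination $s$ of these elements with integer coefficients of size at most $\iota^{1/([K:\bbQ]N_n)}$. For large $i$ we have $s(x_i)\ne0$. Computing the height with $s$ gives
\[ nc\ge\eta\sum_{\fp\in S}k_\fp\log p-[K:\bbQ]\log\|s\|_{\sup}
\ge(\eta-2da\theta)\sum_{\fp\in S}k_\fp\log p-O(\log n). \]
Divide by $n$ and let $n$ tend to infinity.
\end{proof}

\subsection{Intersection theory}

\subsubsection{Polarizations}
Let $\cZ$ be a normal integral scheme, projective and flat over $\cO_K$, with generic fiber $Z$ of dimension $r\ge1$. A \emph{modification} of $\cZ$ is a normalized blow-up. Divisors are pulled back to modifications without change of notation. A \emph{polarization} is a nef arithmetic $\bbR$-divisor $\bar P$ on a modification whose generic fiber $P$ is big. Given one, set
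\[ \pair{\bar M,\bar N}=\frac{\widehat{\deg}(\bar M\cdot\bar N\cdot\bar P^{r-1})}{\deg_K(P^r)},\qquad
s(M)=\frac{\deg_K(M\cdot P^{r-1})}{\deg_K(P^r)}. \]
We use two results from Arakelov geometry.

\begin{theorem}[Hodge index; \cite{Mor,YZ}, {\cite[\S2]{Iko}}]\label{thm:hodge}
If $\bar M$ is a difference of nef arithmetic $\bbR$-divisors and $s(M)=0$, then $\pair{\bar M,\bar M}\le0$.
\end{theorem}

\begin{theorem}[Ikoma {\cite[\S6]{Iko}}]\label{thm:duality}
An arithmetic $\bbR$-divisor $\bar M$ on $\cZ$ is pseudo-effective if $\widehat{\deg}(\bar M\cdot\bar P^r)\ge0$ for every nef $\bar P$ on every modification.
\end{theorem}

The second is the arithmetic analogue of \cite{BDPP}. Consequences for heights such as the following appear in \cite{Bal,Sza}.

\begin{lemma}\label{lem:duality}
Suppose that $\pair{\bar M,\bar P}\ge\gamma$ for every polarization $\bar P$. Let $(z_i)$ be a generic sequence in $Z$ whose height with respect to a big line bundle is bounded. Then $\liminf h_{\bar M}(z_i)\ge\gamma$.
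\end{lemma}

\begin{proof}
Subtracting a real multiple of a fiber of $\cZ$, we may assume $\gamma=0$. By continuity and Theorem \ref{thm:duality}, $\bar M$ is pseudo-effective. So, for a big $\bar N$ and $t>0$, the divisor $\bar M+t\bar N$ is big, and its height is non-negative on a dense open subset. The heights $h_{\bar N}(z_i)$ are bounded above, so we may let $t$ tend to $0$.
\end{proof}

\subsubsection{Vertical divisors}
Let $\Phi$ be the fiber of $\cZ$ at $\fp$, and let $T$ be an $\bbR$-Cartier divisor supported on $\Phi$. The number $\pair{T,N}$ depends only on the restriction of $N$ to the components of $T$. It is non-negative if $T$ is effective and these restrictions are nef. It vanishes if $N$ is a divisor disjoint from $T$. Moreover,
\[ \pair{\Phi,N}=s(N)\log p,\qquad\pair{\Phi,T}=0. \]
By Theorem \ref{thm:hodge}, the quadratic form $\|T\|^2:=-\pair{T,T}$ is positive semi-definite.

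Let $x\colon\cZ\to\cY$ be a dominant morphism. Write $\bar L_x=x^*\bar L$ and $s_x=s(L_x)>0$, and set
\[ \gamma_x(T)=\frac{2\pair{T,L_x}-\|T\|^2}{2s_x}. \]

\begin{lemma}\label{lem:gain}
Let $T=\sum_\fp T_\fp$ be a finite sum of divisors supported on distinct fibers. Then $\pair{\bar L_x+T,\bar P}\ge\sum_\fp\gamma_x(T_\fp)$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:hodge} to $\bar L_x+T-s_x\bar P$, and discard the non-negative terms $\pair{\bar L_x,\bar L_x}$ and $s_x^2\pair{\bar P,\bar P}$. This leaves
\[ 2s_x\pair{\bar L_x+T,\bar P}\ge2\pair{T,L_x}-\|T\|^2. \]
The $T_\fp$ are pairwise orthogonal, and the claim follows.
\end{proof}

\subsection{The contribution of one congruence}

\subsubsection{Statement}
A non-zero ideal on $\cZ$ becomes the ideal of an effective Cartier divisor on a modification. Applying this to a sum of two ideals defines the minimum of two effective $\bbQ$-Cartier divisors $N$ and $N'$. The divisors $N-\min(N,N')$ and $N'-\min(N,N')$ are then disjoint.

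Fix a prime $\fp$ and a type, with data as in \ref{sec:data}. Let $x,y\colon\cZ\to\cY$ be dominant morphisms, assumed distinct in type $\Delta$. On a modification, let $Q$ be the divisor of the pull-back of $I$ by $(x,y)$, and set
\begin{equation}\label{eq:tests}
V=\min(Q,\delta\Phi),\qquad V^c=\delta\Phi-V,\qquad W=\min(\divi x^*R,\delta\Phi).
\end{equation}
These divisors are effective and vertical. The divisor $V^c$ measures the failure of the congruence in Lemma \ref{lem:congruence}.

\begin{proposition}\label{prop:local}
There is a rational number $\epsilon\in(0,1)$, depending only on $a$ and $m$, with the following property. For every polarization, there are effective divisors $T_x,T_y$ supported on $\Phi$ such that
\[ T_x+T_y\le V^c+W/q,\qquad\gamma_x(T_x)+\gamma_y(T_y)\ge\epsilon\,\frac{\log p}{p}. \]
\end{proposition}

\subsubsection{Proof}
Set $\Lambda=qL_x+L_y$ and
\[ u_x=\pair{V^c,L_x},\qquad u_y=\pair{V^c,L_y},\qquad u=qu_x+u_y,\qquad w=\pair{W,L_x}. \]
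These numbers are non-negative. On the components of $V$ we have $y=\Fr\circ x$ or $y=x$, according to the type. So $\Lambda$ restricts to $2qL_x$ on them.

\smallskip\noindent\emph{Step 1: bounds for the norms.}
Near $\Phi$, the divisors $\Lambda$ and $\Lambda-Q$ are globally generated and $\Phi$ is principal. Hence $\Lambda-V$ is nef on $\Phi$. For the same reason $aqL_x-W$ is nef on $\Phi$. It follows that
\begin{gather}
\|V\|^2=\|V^c\|^2=\pair{V^c,V}\le\pair{V^c,\Lambda}=u,\label{eq:normV}\\
\|W\|^2=\pair{\delta\Phi-W,W}\le aq\pair{\delta\Phi-W,L_x}\le aq\delta s_x\log p.\label{eq:normW}
\end{gather}

\smallskip\noindent\emph{Step 2: $u$ and $w$ are not both small.}
On a further modification, the pull-back of $J$ has divisor $mQ+Q'$ with $0\le Q'\le Q$. Set $V'=\min(Q',\delta\Phi)$ and $V''=V-V'$. Then
\[ 0\le V''\le Q-Q',\qquad V''\le\delta\Phi-V'. \]
By (J1), the line bundle $\cO(-mQ-Q')\otimes L_x^{-q}$ is globally generated on the subscheme $Q-Q'$. Therefore
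\begin{equation}\label{eq:negativity}
q\pair{V'',L_x}\le-m\pair{V'',Q}-\pair{V'',Q'}.
\end{equation}
We bound the two terms on the right. The divisor $V''$ is disjoint from $Q'-V'$, so
\[ -\pair{V'',Q'}=-\pair{V'',V'}=\tfrac14\big(\|V\|^2-\|V''-V'\|^2\big)\le u. \]
The divisor $V^c$ is disjoint from $Q-V$, so $\pair{V,Q-V}=\delta s(Q)\log p\ge0$. As $\Lambda-Q$ is nef on $\Phi$, this gives
\[ -\pair{V'',Q}=-\pair{V,Q}+\pair{V',Q}\le\|V\|^2+\pair{V',\Lambda}\le u+2q\pair{V',L_x}. \]
Substituting in \eqref{eq:negativity},
\[ q\pair{V,L_x}\le(m+1)u+(2m+1)q\pair{V',L_x}. \]

Next, (J2) implies $V'\le W+mV^c$. Indeed, in type $\Delta$ it gives $Q'\le\divi x^*R$, hence $V'\le W$. In type $F$ we have $V=Q$ and $V'=Q'$, and $J$ contains $p^m(\pr_1^*R,p)$; so $mV+V'\le m\Phi+W$. Consequently,
\[ q\pair{V,L_x}\le C(u+qw),\qquad C:=2m^2+2m+1. \]
On the other hand,
\[ \delta(qs_x+s_y)\log p=\pair{\delta\Phi,\Lambda}=u+2q\pair{V,L_x}. \]
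With $\kappa=1/(4C+2)$ we conclude that
\begin{equation}\label{eq:alternative}
\max\{u,qw\}\ge\kappa\delta(qs_x+s_y)\log p.
\end{equation}

\smallskip\noindent\emph{Step 3: choice of the divisors.}
Suppose first that $u\ge qw$. Take $T_x=(u_x/u)V^c$ and $T_y=(u_y/u)V^c$. By \eqref{eq:normV}, the Cauchy--Schwarz inequality and \eqref{eq:alternative},
\[ \gamma_x(T_x)+\gamma_y(T_y)\ge\frac1{2qu}\Big(\frac{(qu_x)^2}{qs_x}+\frac{u_y^2}{s_y}\Big)
\ge\frac{u}{2q(qs_x+s_y)}\ge\frac{\kappa}{2}\cdot\frac{\delta}{q}\log p. \]
Otherwise $w\ge\kappa\delta s_x\log p$. Take $T_x=\frac{\kappa}{aq}W$ and $T_y=0$. By \eqref{eq:normW},
\[ \gamma_x(T_x)\ge\frac{\kappa^2}{2a}\cdot\frac{\delta}{q}\log p. \]
Since $\delta/q=1/p$, the proposition holds with $\epsilon=\kappa^2/(2a)$.\qed

\subsection{Proof of Theorem \ref{thm:arith}}

\subsubsection{Choice of the primes}
Suppose that the theorem fails. As $Y$ has countably many closed subsets, there is a generic sequence $(x_i)$ in $Y(\cK)$ with $h(x_i)\le c$ for some $c$. Let $\mathcal{P}$ be the set of all primes if ($\Delta$) holds, and the set of primes unramified in $\cK$ otherwise. Remove from it the finitely many primes excluded in \ref{sec:data}. Then $\sum_{\fp\in\mathcal{P}}\log p/p=\infty$.

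By a diagonal extraction, we may assume that each $\fp\in\mathcal{P}$ is either ramified in $K(x_i)$ for all large $i$, or unramified for all large $i$. This determines its type. We may also assume that $\eta_\fp(x_i)$ has a limit $\eta_\fp$.

Let $\epsilon$ be a constant as in Proposition \ref{prop:local}, valid for the types that occur. By Lemma \ref{lem:sieve}, the sum of $\log p/p$ over the primes with $\eta_\fp>\epsilon/2$ converges. So there is a finite set $S\subset\mathcal{P}$ such that
\begin{equation}\label{eq:choiceS}
\eta_\fp\le\frac\epsilon2\quad\text{for }\fp\in S,\qquad\quad\sum_{\fp\in S}\frac{\log p}{p}>\frac{4c}{\epsilon}.
\end{equation}

\subsubsection{The cube}
For $\fp\in S$ and large $i$, let $\sigma_{\fp,i}$ be the element given by Lemma \ref{lem:congruence} for $x_i$. Consider the points
\[ z_i=\Big(\big(\textstyle\prod_{\fp\in\alpha}\sigma_{\fp,i}\big)x_i\Big)_{\alpha\subset S} \]
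of $Y^{2^{\#S}}$. After extraction, they form a generic sequence in an integral closed subvariety. Let $\cZ$ be the normalization of its closure in the corresponding power of $\cY$.

The projections $f_\alpha\colon\cZ\to\cY$ are dominant. An \emph{edge} is a pair $(\alpha,\fp)$ with $\alpha\subset S$ and $\fp\in S\smallsetminus\alpha$. Each $\fp$ belongs to $2^{\#S-1}$ edges. If $\fp$ has type $\Delta$, then $f_\alpha\ne f_{\alpha\cup\{\fp\}}$, because $\sigma_{\fp,i}\ne1$. So each edge gives divisors $V^c_{\alpha,\fp}$ and $W_{\alpha,\fp}$, by applying \eqref{eq:tests} to $x=f_\alpha$ and $y=f_{\alpha\cup\{\fp\}}$. On a modification where they are all defined, set
\[ \bar M=\sum_{\alpha}f_\alpha^*\bar L+\sum_{(\alpha,\fp)}\big(V^c_{\alpha,\fp}+W_{\alpha,\fp}/q\big), \]
where $q$ is the integer attached to $\fp$.

\subsubsection{Conclusion}
Let $\bar P$ be a polarization. For each edge, Proposition \ref{prop:local} provides a vertical divisor at each of its two endpoints. The edges through a given vertex belong to distinct primes, so Lemma \ref{lem:gain} applies at each vertex. Sum over the vertices. As effective vertical divisors pair non-negatively with $\bar P$, we obtain
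\[ \pair{\bar M,\bar P}\ge2^{\#S-1}\,\epsilon\sum_{\fp\in S}\frac{\log p}{p}. \]

Now compute the height of $z_i$. The $\sigma_{\fp,i}$ commute, so the two coordinates of $z_i$ on an edge $(\alpha,\fp)$ have the form $(x',\sigma_{\fp,i}x')$. By Lemma \ref{lem:congruence}, the height of $z_i$ with respect to $V^c_{\alpha,\fp}$ is zero. Its height with respect to $W_{\alpha,\fp}/q$ is $\eta_\fp(x_i)\log p/p$. Hence
\[ \limsup_ih_{\bar M}(z_i)\le2^{\#S}c+2^{\#S-1}\,\frac\epsilon2\sum_{\fp\in S}\frac{\log p}{p}. \]
Lemma \ref{lem:duality} now gives $\sum_{\fp\in S}\log p/p\le4c/\epsilon$, which contradicts \eqref{eq:choiceS}.\qed

\section{Proof of the main theorem}

\subsection{Setup}\label{sec:setup}
Choose a very ample line bundle $A$ on $X$ such that $A(-D)$ is globally generated. Choose $k$ such that $\Sym^k\Omega_X(\log D)\otimes A^{-1}$ is generated over $U$ by global sections. Set $e=2k\dim X+1$.

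Suppose that the set in the statement is infinite. Then it contains a sequence which is generic in a positive-dimensional integral subvariety $Y_0$ of $U'_{\bar K}$. Since $K^\ab\subset K'^{\,\ab}$ for every finite extension $K'$ of $K$, we may assume that $Y_0$ is defined over $K$.

Take a smooth projective birational model $Y$ of $Y_0$ on which $\pi$ extends to a morphism $f\colon Y\to X$. Blowing up, we arrange that $B=(f^*D)_{\mathrm{red}}$ has simple normal crossings, and that the generic kernel of
\[ f^*\Omega_X(\log D)\longrightarrow\Omega_Y(\log B) \]
extends to a subbundle. The image $G$ of this map is then locally free of rank $\dim Y$.

\subsection{Geometric input}
The bundle $G$ is a quotient of $f^*\Omega_X(\log D)$. So it is nef, and $\Sym^kG\otimes f^*A^{-1}$ is generically generated by global sections. The line bundle $f^*A$ is big and globally generated.

Over $U$ the map $f$ factors through $U'$. Apply the depth hypothesis to a disc transversal to a component of $B$ at a general point. This gives $f^*D\ge eB$, so $(f^*A)(-eB)$ has a non-zero section. By Theorem \ref{thm:geom}, the variety $Y$ satisfies (F) and ($\Delta$) for any very ample $L$.

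\subsection{Arithmetic input}\label{sec:end}
All but finitely many terms of our sequence lift to points of $Y(K^\ab)$. Since $f^*A$ is big, their heights with respect to $L$ are bounded outside a proper closed subset. This contradicts Theorem \ref{thm:arith}.\qed

\subsection{Proof of the variant}
Argue as in \ref{sec:setup}, with $D$ empty and $U'=X$. The hypothesis on ramification persists when $\cK/K$ is replaced by $\cK K'/K'$.

The quotient metric on $G$ induces a smooth semi-positive metric on $\cO_{\bbP(G)}(1)$. Where $f$ is immersive, $G$ is the cotangent bundle of a K\"ahler manifold which inherits both curvature conditions. By \cite[\S1]{BKT}, the curvature of $\cO_{\bbP(G)}(1)$ is therefore positive at some point. Hence $G$ is nef and big. Theorem \ref{thm:geom} with $B$ empty gives (F), and we conclude as in \ref{sec:end}.\qed

\subsection{The examples and the corollary}\label{sec:examples}

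\subsubsection{A numerical criterion}
Let $N$ be the pull-back of an ample class by a morphism from $X$ to a projective variety which is quasi-finite on $U$. Then some $N^j\otimes A^{-1}$ has no base point in $U$.

Suppose that $\Omega_X(\log D)$ is nef. Suppose also that there is $t>0$ such that
\begin{equation}\label{eq:criterion}
\deg M\ge t\deg\nu^*N
\end{equation}
for every smooth projective curve $\nu\colon C\to X_\bbC$ meeting $U$ and every invertible quotient $M$ of $\nu^*\Omega_X(\log D)$. We claim that $\Omega_X(\log D)$ is ample over $U$.

Let $\xi$ be the tautological class on $\bbP(\Omega_X(\log D))$. By \cite{BDPP}, the class $\xi-(t/j)A$ is pseudo-effective on every subvariety whose image meets $U$. As $\xi+A$ is ample, $\xi$ is big on such a subvariety. By Nakamaye's theorem \cite{Nak}, the augmented base locus of $\xi$ lies over $D$. Its image in $X$ is the augmented base locus of the vector bundle \cite{BKK}, which proves the claim.

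\subsubsection{Ball quotients}
Nefness is \cite[Theorem 3]{Cad}. The bisectional curvature of the Bergman metric is bounded above by a negative constant. By the estimates of \cite[\S\S2--3]{Cad}, this gives \eqref{eq:criterion} for $N=\omega_X(D)$, which comes from an ample class on the minimal compactification. Loops around boundary discs are non-trivial unipotent elements of a residually finite lattice, so \ref{sec:depth} applies.

\subsubsection{Moduli of curves}
Let $X$ be a smooth level cover of $\overline{\mathcal{M}}_g$ as in \cite{Loo}, blown up along strata so that the boundary has simple normal crossings. Then $\Omega_X(\log D)$ is the direct image of the square of the relative dualizing sheaf of the universal curve. It is nef \cite{Kol}.

Let $f\colon\Sigma\to C$ be a family of stable curves with smooth generic fiber, and let $\omega$ be its relative dualizing sheaf. Set $\tau=(\omega\cdot\omega)/(4g(g-1))$. For a section $\sigma$, the Hodge index theorem applied to $(2g-2)\sigma-\omega$ on the minimal resolution gives the classical bound $\omega\cdot\sigma\ge\tau$. This remains valid after base change, so $\omega$ minus $\tau$ times a fiber is nef. By semi-positivity of direct images \cite[Chapter 2]{Vie}, every invertible quotient of $f_*\omega^{\otimes2}$ has degree at least $\tau$. This is \eqref{eq:criterion} for the class $\kappa_1$, which is ample on the coarse moduli space \cite{Cor}.

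Loops around boundary discs are non-trivial products of commuting positive Dehn twists. Mapping class groups are residually finite \cite{Gro}, so covers of every depth exist.

Finally, a bound for the stable Faltings height bounds the height on the Satake compactification of $\mathcal{A}_g$ \cite{Fal}. The Torelli map is quasi-finite on $U$, so it also bounds $h$. The corollary follows from the main theorem.\qed

\end{document}
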